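\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OQ}{\overline{\mathbb Q}}
\newcommand{\Qab}{\mathbb Q^{\rm ab}}
\newcommand{\T}{\mathbb T}
\newcommand{\KK}{\mathcal K}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\bbe}{\boldsymbol\beta}
\newcommand{\bxi}{\boldsymbol\xi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Progressions in the Skolem--Mahler--Lech theorem]
{The number of progressions in the Skolem--Mahler--Lech theorem}
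\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ be a linear recurrence sequence of order $t\geq 2$ over a field of
characteristic zero, and let $\nu(u)$ be the least number of single integers and
arithmetic progressions whose union is the zero set of $u$. Schmidt bounded
$\nu(u)$ by a triple exponential in $t$, and Amoroso and Viada lowered this to
$\exp\exp(70t)$. We prove that $\nu(u)\leq t^{ct}$ with an absolute constant $c$,
without any hypothesis on the characteristic roots or their multiplicities. In
particular, a non-degenerate sequence has at most $t^{ct}$ zeros. An example shows
that $c$ must be at least $1$. Thus the logarithm of the largest value of $\nu(u)$
has order of magnitude exactly $t\log t$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ is an algebraically closed field of characteristic zero. A sequence
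$u=(u_m)_{m\in\Z}$ in $K$, not identically zero, is a linear recurrence sequence if
it satisfies a relation $u_{m+t}=b_1u_{m+t-1}+\cdots+b_tu_m$ with
$b_1,\ldots,b_t\in K$ and $b_t\neq0$. The least possible $t$ is its order. We then have
\begin{equation}\label{1.1}
u_m=P_1(m)\alpha_1^m+\cdots+P_k(m)\alpha_k^m ,
\end{equation}
where $\alpha_1,\ldots,\alpha_k\in K^*$ are distinct, $P_i\in K[X]$ has degree
$t_i-1$, and $t_1+\cdots+t_k=t$. The sequence is \emph{simple} if all $t_i$ equal $1$,
and \emph{non-degenerate} if no quotient $\alpha_i/\alpha_j$ with $i\neq j$ is a root
of unity. Our subject is the equation
\begin{equation}\label{1.2}
u_m=0\quad\mbox{in $m\in\Z$.}
\end{equation}
By a \emph{progression} we mean a set $m_0+q\Z$ with integers $m_0$ and $q\geq0$, so
that single integers count as progressions. The Skolem--Mahler--Lech theorem says that
the set of solutions of \eqref{1.2} is a finite union of progressions. Let $\nu(u)$
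be the least number of progressions needed.

Consider first simple sequences. For these, \eqref{1.2} is a linear equation whose
unknowns run through a multiplicative group of rank at most one. From their work on
such equations, Evertse, Schlickewei and Schmidt \cite{ESS} obtained
$\nu(u)\leq\exp((6t)^{3t})$. In 2009, Amoroso and Viada \cite{AV1} replaced this by
$\exp(O(t^5\log t))$.

Multiple roots make the problem much harder. In 1999, Schmidt \cite{S1} settled the
long-standing conjecture that the number of zeros of a non-degenerate sequence is
bounded in terms of its order alone. Soon afterwards \cite{S2} he proved
$\nu(u)\leq\exp\exp\exp(20t)$ for all sequences. Following an improvement by Allen
\cite{Al}, Amoroso and Viada \cite{AV2} removed one exponential and reached
\[
\nu(u)\leq\exp\exp(70t).
\]
We know of no better published bound for arbitrary sequences. Here we remove another
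exponential, and arrive at the true order of magnitude of the exponent.

\begin{theorem}
There is an effectively computable absolute constant $c$ such that, for every linear
recurrence sequence $u$ in $K$ of order $t\geq2$, the set of solutions of
\eqref{1.2} is a union of at most $t^{ct}$ progressions.
\end{theorem}

A non-degenerate sequence cannot vanish on an infinite progression. This gives the
following bound for the zero multiplicity.

\begin{corollary}
A non-degenerate linear recurrence sequence in $K$ of order $t\geq2$ has at most
$t^{ct}$ zeros.
\end{corollary}

Let $\nu(t)$ be the maximum of $\nu(u)$ over all sequences of order at most $t$.
The Theorem and an elementary example give
\begin{equation}\label{1.3}
(1-o(1))\,t\log t\ \leq\ \log\nu(t)\ \leq\ c\,t\log t .
\end{equation}
The sequences in the example are degenerate, and we do not claim that the Corollary
is sharp. The non-degenerate sequences of Bavencoffe and B\'ezivin \cite{BB} have only
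about $t^2/2$ zeros, and whether a polynomial bound holds in that case is left open.

As in Evertse's paper \cite{Ev}, we forget the coefficients of the equation and study
the rank of a matrix built from its solutions. We argue by induction on this rank, and
two observations keep the cost of the induction low. First, a set of solutions whose
rank is smaller by $s$ gives rise to a linear relation with at most $s+2$ terms.
Applying the Subspace Theorem and Kummer theory only to these short relations, we pay a
factor $t^{O(s)}$ for lowering the rank by $s$. The second observation concerns the
range in which the heights of the powers $(\alpha_i/\alpha_j)^m$ do not outweigh those
of the polynomial factors. Eliminating these factors would produce equations with
exponentially many terms. Instead, we view many solutions in this range as a single
point of an unlikely intersection in a torus. We count the conjugates of that point by
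B\'ezout's inequality, in which the size of the polynomial factors plays no role. Here
we follow a method of Bombieri, Masser and Zannier \cite{BMZ}.

Section 2 lists the results that we take from the literature, and Section 3 draws
three consequences. Section 4 sets up the induction, Sections 5 and 6 lower the rank,
and Section 7 deals with the remaining range. The Theorem is proved in Section 8.
Section 9 contains the example.

\section{Results on heights and linear equations}

The constants $c_1,c_2,\ldots$ and those implied by $O$ are positive, absolute and
effective. We write $\zeta_q$ for a primitive $q$-th root of unity, and $\Qab$ for the
field generated by all roots of unity. Tuples are multiplied coordinatewise. A sum is
\emph{non-degenerate} if none of its non-empty proper subsums vanishes.

For a place $v$ of a number field $F$ above $p\leq\infty$, let $\|\cdot\|_v$ be
normalized so as to extend $|\cdot|_p^{[F_v:\Q_p]/[F:\Q]}$. The height of a non-zero
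vector $\by$ is $h(\by)=\sum_v\log\max_i\|y_i\|_v$, and the height of a number $\gamma$
is $h(\gamma)=h((1,\gamma))$.

The first result is the interval form of the Subspace Theorem, due to Evertse and
Ferretti \cite[Theorem 1.2 and (1.7)]{EF}. Let $F$ be a number field and $d\geq2$. For
each place $v$ of $F$ choose $d$ distinct forms $L_{1v},\ldots,L_{dv}$ among
$X_1,\ldots,X_d,X_1+\cdots+X_d$, and reals $c_{1v},\ldots,c_{dv}$ with sum $0$. Assume
that $L_{iv}=X_i$ and $c_{iv}=0$ for almost all $v$, and that
$\sum_v\max_ic_{iv}\leq1$. For $Q\geq1$ and $\bx\in F^d$ put
\[
H_Q(\bx)=\prod_v\max_i\|L_{iv}(\bx)\|_vQ^{-c_{iv}}.
\]
This is extended to $\OQ^d$ as follows: at a place $w\mid v$ of a finite extension $E$
of $F$, one uses the same forms and the exponents $c_{iv}[E_w:F_v]/[E:F]$.

\begin{prop}\label{EF}
Let $0<\delta\leq1$. There is a proper subspace $T$ of $\OQ^d$, defined by the
vanishing of certain sums $\sum_{i\in I}X_i$, with the following property. If $Q$ runs
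through the reals $\geq d^{1/\delta}$ such that $H_Q(\bx)\leq Q^{-\delta}$ for some
$\bx\in\OQ^d\setminus T$, then $\log Q$ stays in a union of at most
$10^54^dd^{10}\delta^{-2}\log(6d/\delta)$ intervals of the shape
$[y,\,y\,\delta^{-1}\log 6d]$.
\end{prop}

The next statement is a weak form of the main theorem of Evertse and Zannier \cite{EZ}.
The cases $n=2$ and $r=0$ are trivial, and a coset is reduced to a group by changing
the coefficients.

\begin{prop}\label{EZ}
Let $\KK$ be a field containing $\OQ$, let $n\geq2$, and let
$a_1,\ldots,a_{n-1}\in\KK^*$. In a coset of a subgroup of rank $r$ of
$(\KK^*/\OQ^*)^{n-1}$, at most $n^{2r+1}$ elements are represented by non-degenerate
solutions of $a_1x_1+\cdots+a_{n-1}x_{n-1}=1$.
\end{prop}

We also need crude forms of two lower bounds for heights. The first is due to Amoroso
and Zannier \cite{AZ}. The second is the hypersurface case of the explicit theorem of
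Amoroso and Viada \cite{AV3} on small points of varieties defined over $\Q$. A torsion
coset is a translate of a subtorus by a point of finite order.

\begin{prop}\label{AZ}
If $\gamma\in\OQ^*$ is not a root of unity and $[\Qab(\gamma):\Qab]\leq D$, then
$h(\gamma)\geq(c_1D^2)^{-1}$.
\end{prop}

\begin{prop}\label{AV}
Let $n\geq2$, and let $f\in\Q[X_1,\ldots,X_n]$ be non-zero and of degree at most
$\delta$. Every zero $\bz\in(\OQ^*)^n$ of $f$ with
\[
h(z_1)+\cdots+h(z_n)<\delta^{-1}(2\log3\delta)^{-n^{c_2}}
\]
lies in a torsion coset on which $f$ vanishes identically.
\end{prop}

Finally, we use B\'ezout's inequality in the following form. If a subvariety of
$(\OQ^*)^n$ is defined by any number of polynomials of degree at most $\delta$,
together with further polynomials of degrees at most $\delta_1,\ldots,\delta_j$
(all these bounds being $\geq1$), then it has at most $\delta^n\delta_1\cdots\delta_j$
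irreducible components.

\section{Three lemmas on heights}

\begin{lemma}\label{scales}
Let $n\geq2$ and $\bbe\in(\OQ^*)^n$. Consider the positive integers $\tau$ with
$\tau h(\bbe)\geq2n^2$ for which there is a non-degenerate relation
\[
z_1\beta_1^\tau+\cdots+z_n\beta_n^\tau=0\quad\mbox{with }
\bz\in(\OQ^*)^n,\ \ h(\bz)\leq\frac{\tau h(\bbe)}{2n}.
\]
If $n=2$ there are no such $\tau$. In general they lie in a union of $e^{O(n)}$
intervals $[x,2x]$.
\end{lemma}

\begin{proof}
For $n=2$ the relation would give $h(\bz)=\tau h(\bbe)$. Let $n\geq3$ and
$h(\bbe)>0$. We use Proposition \ref{EF} with $d=n-1$ and $F=\Q(\bbe)$. Put $L_i=X_i$
for $i<n$ and $L_n=X_1+\cdots+X_{n-1}$. For each place $v$ let $i(v)$ be the largest
index at which $\|\beta_i\|_v$ is maximal, and let $b_v$ be the mean of
$\log\|\beta_i\|_v$ over $i\neq i(v)$. At $v$ we take the forms $L_i$ with $i\neq i(v)$,
and the exponents
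\[
c_{iv}=\frac{\log\|\beta_i\|_v-b_v}{2h(\bbe)}.
\]
The product formula gives $\sum_vb_v=-h(\bbe)/(n-1)$, so
$\sum_v\max_ic_{iv}\leq1$.

Given $\tau$, put $\log Q=2\tau h(\bbe)$ and $\bx=(z_i\beta_i^\tau)_{i<n}$. Then
$Q\geq d^{4n}$, and $\bx\notin T$ because the relation is non-degenerate. Further,
\[
\log H_Q(\bx)\leq h(\bz)+\tau\sum_vb_v\leq-\frac{\tau h(\bbe)}{2n}=-\frac{\log Q}{4n}.
\]
The lemma follows on taking $\delta=1/(4n)$.
\end{proof}

The second lemma rests on the equidistribution of the conjugates of a number of small
height (compare \cite{Bi}, \cite{AP}). We prove the little that we need. Note that the
size of the coefficients of a relation does not enter.

\begin{lemma}\label{indep}
Let $R\geq2$ and $\gamma_1,\ldots,\gamma_R\in\OQ^*$. Suppose that
$0<h(\gamma_i/\gamma_j)\leq R^{-c_3}$ for all $i\neq j$, where $c_3$ is sufficiently
large. Then $\gamma_1,\ldots,\gamma_R$ are linearly independent over $\Qab$.
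\end{lemma}

\begin{proof}
Put $\varepsilon=R^{-c_3}$. Suppose that $\sum b_i\gamma_i=0$, where the $b_i$ lie in a
cyclotomic field $F$ and are not all zero. For $z\in\mathbb C$ put $z^*=z$ if
$|z|\leq1$, and $z^*=1/\bar z$ otherwise.

Let $\gamma=\gamma_i/\gamma_j$ with $i\neq j$, and let $D=[F(\gamma):F]$. By
Proposition \ref{AZ}, $D\geq(c_1\varepsilon)^{-1/2}\geq2$. For an embedding
$\iota:F\to\mathbb C$, let $z_1,\ldots,z_D$ be the images of $\gamma$ under the
extensions of $\iota$, and put
\[
\mu_\iota(\gamma)=\frac1D\sum_\nu z_\nu^*,\qquad
\lambda_\iota(\gamma)=\frac1D\sum_\nu\log^+|z_\nu|,\qquad a=\tfrac12\mu_\iota(\gamma).
\]
The determinant with entries $(z_\nu-a)^e(1-\bar az_\nu)^{D-1-e}$, $0\leq e<D$, has
absolute value $\prod_{\nu<\nu'}(1-|a|^2)|z_\nu-z_{\nu'}|$. We estimate it by
Hadamard's inequality, using
\[
\max(|z-a|,|1-\bar az|)=\max(1,|z|)\,|1-\bar az^*|,\qquad
\frac1D\sum_\nu|1-\bar az_\nu^*|^2\leq1-3|a|^2 .
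\]
Let $\mathfrak d\in F^*$ be the discriminant of the monic minimal polynomial of
$\gamma$ over $F$. As $(1-3|a|^2)/(1-|a|^2)\leq\exp(-2|a|^2)$, we get
\[
\frac{\log|\iota(\mathfrak d)|}{D(D-1)}\leq
\frac{\log D}{D-1}+2\lambda_\iota(\gamma)-\tfrac12|\mu_\iota(\gamma)|^2 .
\]
For the embeddings of $F$ in $\OQ_p$, the analogous inequality holds with only the
middle term on the right. By the product formula, the mean of $|\mu_\iota(\gamma)|^2$
over the complex embeddings is therefore at most
$4h(\gamma)+2(\log D)/(D-1)=O(\varepsilon^{1/4})$. So the mean of $|\mu_\iota(\gamma)|$
is $O(\varepsilon^{1/8})$. The mean of $\lambda_\iota(\gamma)$ is at most $\varepsilon$.

Now fix $\iota$, choose $j$ with $|\iota(b_j)|$ maximal, and put
$b_i'=\iota(b_i/b_j)$. For an extension $\sigma$ of $\iota$ to
$F(\gamma_1,\ldots,\gamma_R)$, the numbers $y_i=\sigma(\gamma_i/\gamma_j)$ satisfy
$1+\sum_{i\neq j}b_i'y_i=0$. Hence
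\[
\Big|1+\sum_{i\neq j}b_i'y_i^*\Big|\leq3R\sum_{i\neq j}\log^+|y_i| .
\]
Indeed, this is trivial if some $|y_i|>e$, and otherwise
$|y_i-y_i^*|\leq3\log^+|y_i|$ for all $i$. Averaging over $\sigma$ gives
\[
1\leq\sum_{i\neq j}\big(|\mu_\iota(\gamma_i/\gamma_j)|
+3R\,\lambda_\iota(\gamma_i/\gamma_j)\big).
\]
We extend the sum to all pairs of distinct indices and average over $\iota$. This gives
$1=O(R^3\varepsilon^{1/8})$, which is false when $c_3$ is large.
\end{proof}

The third lemma is related to the relative Lehmer bound of Delsinne \cite{De}. It is
weaker in that $w$ occurs, but its exponent is polynomial in $r$, which we need.

\begin{lemma}\label{lehmer}
Let $\gamma_1,\ldots,\gamma_r\in\OQ^*$ be multiplicatively independent, where $r\geq1$.
Let $w,D$ be positive integers with
$[\Q(\zeta_w,\gamma_1,\ldots,\gamma_r):\Q(\zeta_w)]\leq D$. Then
\[
D\,h(\gamma_1)\cdots h(\gamma_r)\geq(2\log3Dw)^{-(2r)^{c_4}} .
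\]
\end{lemma}

\begin{proof}
Put
\[
L=\lceil c_1\rceil D^2w,\quad\delta=(r+1)L,\quad
\Theta=(2\log3\delta)^{(r+1)^{c_2}},\quad P=2r\delta\Theta .
\]
By Proposition \ref{AZ} we have $Ph(\gamma_i)\geq1$. So
$a_i=\lceil Ph(\gamma_i)\rceil$ is at most $2Ph(\gamma_i)$. Choose $z_i$ with
$z_i^{a_i}=\gamma_i$; then $h(z_i)\leq1/P$.

Suppose that $D\prod h(\gamma_i)\leq(L/2P)^r$. Then $\Q(\zeta_w,z_1,\ldots,z_r)$ has
degree at most $L^r$ over $\Q(\zeta_w)$. So some non-zero polynomial over $\Q(\zeta_w)$,
of degree at most $L$ in each variable, vanishes at $(z_1,\ldots,z_r)$. Write it as
$f(\zeta_w,X_1,\ldots,X_r)$, with $f\in\Q[X_0,\ldots,X_r]$ of degree at most $\delta$.
Since $r/P<(\delta\Theta)^{-1}$, Proposition \ref{AV} shows that $f$ vanishes on a
torsion coset through $(\zeta_w,z_1,\ldots,z_r)$. The $z_i$ are multiplicatively
independent, so this coset contains $\{\zeta_w\}\times(\OQ^*)^r$, a contradiction.
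Hence $D\prod h(\gamma_i)>(4r(r+1)\Theta)^{-r}$, which implies the lemma.
\end{proof}

\section{Admissible sets}

Fix integers $k\geq2$ and $t_1,\ldots,t_k\geq1$, and put $t=t_1+\cdots+t_k$. We index
the coordinates of $t$-dimensional space by the pairs $l=(i,\kappa)$ with
$1\leq i\leq k$, $0\leq\kappa<t_i$, and say that $l$ lies \emph{over} $i$. If
$(\xi_1,\ldots,\xi_k)$ is a $k$-tuple, we then also write $\xi_l$ for $\xi_i$. A
\emph{cut} is a non-empty proper subset $S$ of $\{1,\ldots,k\}$. For a vector $\bx$,
let $\bx_S$ be obtained by replacing by $0$ the coordinates that do not lie over $S$.

Let $\T=\{1\}\times(\OQ^*)^{k-1}$ and $\bal\in\T$. For $m\in\Z$ and a $k$-tuple $\bxi$
put
\[
\bx(m,\bxi)=(m^\kappa\xi_i)_{(i,\kappa)},\qquad\bx(m)=\bx(m,\bal^m).
\]
For a finite set $Z\subset\Z$, let $V(Z)$ be the span of the $\bx(m)$ with $m\in Z$.
Its dimension is the \emph{rank} of $Z$. The \emph{defect} of a subset $B$ of $Z$ is
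$\dim V(Z)-\dim V(B)$. We call $Z$ \emph{admissible} (for $\bal$) if
\begin{gather}
\mbox{the points $\bal^m$ ($m\in Z$) are distinct,}\label{A1}\\
\bx(m)_S\notin V(Z)\quad\mbox{for every $m\in Z$ and every cut $S$.}\label{A2}
\end{gather}
The Theorem will be deduced from the following statement, whose proof is completed in
Section 8.

\begin{prop}\label{main}
An admissible set has at most $t^{O(t)}$ elements.
\end{prop}

Subsets of admissible sets are admissible. Further, suppose that $Z=m_0+gZ'$ with a
non-zero integer $g$. Then $\bx(m_0+gm)$ is the image of $\bx(m,(\bal^g)^m)$ under a
fixed invertible linear map, which commutes with the maps $\bx\mapsto\bx_S$. So we may
pass from $(Z,\bal)$ to $(Z',\bal^g)$ without affecting admissibility, ranks or
defects. In particular we may translate $Z$ while keeping $\bal$.

A \emph{circuit} of a subspace $U$ of a coordinate space is a non-zero vector of $U$
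with minimal support. The circuits span $U$, and each has at most
$\operatorname{codim}U+1$ non-zero coordinates. If $U$ is spanned by the columns of a
matrix, then by Cramer's rule every circuit of $U$ or of $U^\perp$ is proportional to a
vector whose non-zero coordinates are, up to sign, minors of that matrix. Here
$U^\perp$ is taken with respect to $\ba\cdot\bx=\sum a_lx_l$.

\begin{lemma}\label{circuit}
Let $Z$ be admissible, let $\mathcal A$ be a basis of $V(Z)^\perp$ consisting of
circuits, and let $S$ be a cut. Let $B\subseteq Z$ be non-empty and of defect $s$. Then
there are $\ba\in\mathcal A$, with support $A$ say, a circuit $\by$ of the projection
of $V(B)$ to $\OQ^A$, and a set $I\subseteq A$ with $|I|\leq s+2$, such that
\begin{equation}\label{short}
\sum_{l\in I}a_ly_l=0 ,
\end{equation}
this sum is non-degenerate, and some but not all elements of $I$ lie over $S$.
\end{lemma}

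\begin{proof}
Take $m\in B$. By \eqref{A2} there is $\ba\in\mathcal A$ with $\ba\cdot\bx(m)_S\neq0$.
Since $\ba$ is a circuit, the projection of $V(Z)$ to $\OQ^A$ is a hyperplane. So the
projection $U$ of $V(B)$ has codimension at most $s+1$. The linear form
$\by\mapsto\ba\cdot\by_S$ is not zero on $U$, hence not zero at some circuit $\by$ of
$U$. This circuit has at most $s+2$ non-zero coordinates, and $\ba\cdot\by=0$. Split the
non-zero terms of $\ba\cdot\by$ into minimal vanishing subsums. In one of these, the
terms over $S$ have non-zero sum. Let $I$ be its index set.
\end{proof}

Next we show that large admissible sets are rigid. Let $Z$ be admissible of rank
$\rho$. Let $X\subseteq\T^Z$ be the variety of tuples $(\bxi_m)_{m\in Z}$ such that
\begin{equation}\label{X}
\operatorname{rank}\{\bx(m,\bxi_m):m\in Z\}\leq\rho .
\end{equation}
It is defined by polynomials over $\Q$ of degree at most $t$, and it contains the point
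$\bp=(\bal^m)_{m\in Z}$.

\begin{lemma}\label{rigid}
Assume that $|Z|>t^{4t}$. Let $W$ be an irreducible subvariety of $X$ through $\bp$,
with function field $\KK$. View the $\bxi_m$ as tuples of functions on $W$, and suppose
that their classes in $(\KK^*/\OQ^*)^k$ generate a group $G$ of rank at most $t$. Then
$\bxi_m/\bxi_{m'}$ is constant on $W$ for some $m\neq m'$ in $Z$.
\end{lemma}

\begin{proof}
The vectors $\bx(m,\bxi_m)$ span a subspace of $\KK^t$ of dimension at most $\rho$. If
we adjoin any $\bx(m,\bxi_m)_S$, the rank is at least $\rho+1$, because this is so at
$\bp$. Hence there is $\ba\in\KK^t$ such that, for all $m\in Z$ and all cuts $S$,
\begin{equation}\label{ff}
\ba\cdot\bx(m,\bxi_m)=0,\qquad\ba\cdot\bx(m,\bxi_m)_S\neq0 .
\end{equation}
For each $m$, split the non-zero terms of the first sum into minimal vanishing subsums,
with index sets $J_1,\ldots,J_b$. Each has at least two terms, so there are at most
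$t^t$ possibilities for this collection of sets. We fix one, and consider only the $m$
that give rise to it.

Choose $l_j\in J_j$, and let $\pi_j$ be the homomorphism on $G$ sending the class of
$\bxi$ to the class of $(\xi_l/\xi_{l_j})_{l\in J_j\setminus\{l_j\}}$. Join two elements
of $\{1,\ldots,k\}$ if some $J_j$ has indices over both. By \eqref{ff} this graph is
connected. Since first coordinates equal $1$, the map $(\pi_1,\ldots,\pi_b)$ is
injective on $G$.

Put $G_0=G$ and $G_j=G_{j-1}\cap\ker\pi_j$, and let $r_j$ be the rank of
$\pi_j(G_{j-1})$. Then $\sum r_j\leq t$. Once the images of $\bxi_m$ under
$\pi_1,\ldots,\pi_{j-1}$ are fixed, its image under $\pi_j$ lies in a fixed coset of
$\pi_j(G_{j-1})$. Divide the $j$-th subsum by its term with index $l_j$. The powers of
$m$ are constants, so Proposition \ref{EZ} leaves at most $|J_j|\,t^{2r_j}$
possibilities for that image. Altogether the $\bxi_m$ with $m\in Z$ represent at most
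$t^t\,2^t\,t^{2t}\leq t^{4t}$ classes. So two of them represent the same class.
\end{proof}

\begin{lemma}\label{isolated}
If $|Z|>t^{4t}$, then $\bal$ is an isolated point of
$Y=\{\bxi\in\T:(\bxi^m)_{m\in Z}\in X\}$.
\end{lemma}

\begin{proof}
Otherwise $Y$ contains an irreducible curve through $\bal$. Let $W$ be the closure of
its image in $X$. Then $G$ is cyclic and no $\bxi_m/\bxi_{m'}$ with $m\neq m'$ is
constant, contrary to Lemma \ref{rigid}.
\end{proof}

\section{Division into residue classes}

The argument of this section goes back in spirit to Mann's treatment \cite{Ma} of
vanishing sums of roots of unity. Suppose that we are given a number field $F$, a prime
$p$, a number $\theta$ with $\theta^p\in F^*$, and integers $e_1,\ldots,e_k$, such that
\begin{equation}\label{R}
\left\{
\begin{array}{l}
\alpha_i\in\theta^{e_i}F\ \mbox{for all $i$, and the $e_i$ are not all congruent
modulo $p$;}\\[0.1cm]
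\mbox{any at most $\max(t,p-1)$ of $1,\theta,\ldots,\theta^{p-1}$ are linearly
independent over $F$.}
\end{array}\right.
\end{equation}

\begin{lemma}\label{classes}
Assume \eqref{R}. Let $Z$ be admissible and not contained in one residue class modulo
$p$. Then each non-empty set $Z_j=Z\cap(j+p\Z)$ has positive defect, and at most
$t^{10s}$ of them have defect $s$.
\end{lemma}

\begin{proof}
Let $S$ be the cut $\{i:e_i\equiv e_1\bmod p\}$, and let $\Theta$ be the diagonal matrix
with entries $\theta^{e_l}$. The space $\Theta^{-j}V(Z_j)$ is spanned by vectors in $F^t$.

Suppose that $V(Z_j)=V(Z)$, and take $m\in Z\setminus Z_j$. We have
\[
\Theta^{-j}\bx(m)=\sum_e\theta^{e(m-j)}\mathbf w_e ,
\]
where $e$ runs through the at most $t$ distinct residues of the $e_i$, and
$\mathbf w_e\in F^t$ is supported on the indices $l$ with $e_l\equiv e$. By \eqref{R},
a linear form over $F$ that vanishes on $\Theta^{-j}V(Z)$ vanishes at every
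$\mathbf w_e$. Hence $\bx(m)_S\in V(Z)$, contrary to \eqref{A2}. So all defects are
positive.

Now let $s\geq1$. We may assume that $p>t^{s+2}$. Fix $\mathcal A$, and apply Lemma
\ref{circuit} to each non-empty $Z_j$ of defect $s$. There are at most $t^{s+3}$
possibilities for $(\ba,I)$. Fix one, put $n=|I|$, and let $\mathcal J$ be the set of
residues $j$ that lead to it. Note that $n!\leq t^{s+2}\leq p-1$. For $j\in\mathcal J$
we obtain, after scaling, a vector $\by(j)\in\OQ^I$ with
\[
y_l(j)\in\theta^{e_lj}F,\qquad\ba\cdot\by(j)=0,\qquad\ba\cdot\by(j)_S\neq0 .
\]
Let $\by(j_1),\ldots,\by(j_d)$ be a basis of the space spanned by these vectors. For
$j\in\mathcal J$, this space contains $\by(j)$ but not $\by(j)_S$. So on a suitable set
of $d+1$ coordinates,
\[
\det(\by(j),\by(j_1),\ldots,\by(j_d))=0,\qquad
\det(\by(j)_S,\by(j_1),\ldots,\by(j_d))\neq0 .
\]
Expand the first determinant. It has at most $n!$ terms. Each belongs to a tuple
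$(l_0,\ldots,l_d)$ of distinct elements of $I$, and is an element of $F$ times $\theta$
to the power
\[
e_{l_0}j+e_{l_1}j_1+\cdots+e_{l_d}j_d .
\]
The terms with $l_0$ over $S$ add up to the second determinant. By \eqref{R}, the
exponent of one of them must be congruent modulo $p$ to the exponent of a term with
$l_0$ not over $S$. The coefficients of $j$ in these two exponents are incongruent, so
the two tuples determine $j$. Hence $|\mathcal J|\leq n!^2\leq t^{2s+4}$. In total there
are at most $t^{3s+7}\leq t^{10s}$ residues.
\end{proof}

From now on we write
\[
\eta=\max_{i,j}h(\alpha_i/\alpha_j).
\]
As $\alpha_1=1$, we have $h(\alpha_i)\leq\eta$ for all $i$.

\begin{lemma}\label{stable}
Suppose that \eqref{R} holds for no choice of $F,p,\theta,e_1,\ldots,e_k$. Then
\begin{equation}\label{St}
\Q(\zeta_q,\bal)=\Q(\zeta_q,\bal^q)\quad\mbox{for every $q\geq1$.}
\end{equation}
If moreover $\eta=0$, then $\bal$ has order at most $t!$.
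\end{lemma}

\begin{proof}
If \eqref{St} fails for $q$, then $\Q(\zeta_q,\bal)/\Q(\zeta_q,\bal^q)$ is a non-trivial
Kummer extension. Take an automorphism $\sigma$ of prime order $p$, and let $F$ be its
fixed field. Each $\sigma(\alpha_i)/\alpha_i$ is a $q$-th root of unity. It thus lies in
$F$, and so is a $p$-th root of unity. Let $\theta$ be an $\alpha_i$ that is moved by
$\sigma$. Then $\theta^p\in F$, $[F(\theta):F]=p$, and every $\alpha_i$ lies in some
$\theta^{e_i}F$. Since $\alpha_1=1$, this gives \eqref{R}, a contradiction.

If $\eta=0$, then $\bal$ has finite order $w$. If $p^2\mid w$ for a prime $p$, then
\eqref{St} fails for $q=p$. So $w$ is square-free. If $w$ had a prime factor $p>t$, then
\eqref{R} would hold with $F=\Q(\zeta_{w/p})$ and $\theta=\zeta_p$. Hence $w$ divides
$t!$.
\end{proof}

\section{Division into intervals}

\begin{lemma}\label{intervals}
Let $\eta>0$, and let $Z$ be admissible with $|Z|\geq2$. Then $Z$ is the union of a set
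$Z^*$ and of sets of positive defect, at most $t^{O(s)}$ of which have defect $s$. Here
$Z^*$ is empty, or lies in an interval whose length $M\geq3$ satisfies
\begin{equation}\label{range}
\eta M\leq t^{O(1)}\log M .
\end{equation}
\end{lemma}

\begin{proof}
Among the subsets of $Z$ of defect $0$ choose one, $B_0$, of least diameter $\ell$. By
\eqref{A1} the rank of $Z$ is at least $2$, so $\ell\geq1$. After a translation,
$B_0\subseteq[0,\ell]$. Let $\ell_*$ be the least real $x\geq3$ with $\log x\leq\eta x$,
and put
\[
\varepsilon=(16t^4)^{-1},\qquad\lambda=16\varepsilon^{-2},\qquad
R=\lambda\max(\ell,\ell_*).
\]
For $\tau\geq R$ we have
$(\log\tau)/\tau\leq\eta(1+\log\lambda)/\lambda\leq2\eta/\sqrt\lambda$. Therefore
\begin{equation}\label{far}
\log2\tau\leq\varepsilon\eta\tau\quad\mbox{and}\quad\ell\leq\varepsilon\tau
\qquad\mbox{for $\tau\geq R$.}
\end{equation}

Consider first $Z\cap[-R,R]$. If $\ell_*\leq3\ell$, we cover $[-R,R]$ by $6\lambda+1$
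half-open intervals of length $\ell$. By the choice of $\ell$, each meets $Z$ in a set
of positive defect, and we take $Z^*=\emptyset$. If $\ell_*>3\ell$, then $\ell_*>3$, so
$\eta\ell_*=\log\ell_*$. In this case we take $Z^*=Z\cap[-R,R]$ and $M=2\lambda\ell_*$,
and we have $\eta M\leq2\lambda\log M$.

It remains to treat the elements $m>R$, since those with $m<-R$ are reduced to these by
the substitution $m\mapsto\ell-m$, $\bal\mapsto\bal^{-1}$. Join $i$ and $j$ if
$h(\alpha_i/\alpha_j)<\eta/t$. By the triangle inequality this graph is not connected.
So there is a cut $S$ with
\begin{equation}\label{cut}
h(\alpha_i/\alpha_j)\geq\eta/t\quad\mbox{for $i\in S$, $j\notin S$.}
\end{equation}
Divide $(R,\infty)$ into the intervals $((1+\varepsilon)^jR,(1+\varepsilon)^{j+1}R]$.
Let $B$ be a non-empty intersection of $Z$ with one of them, let $s$ be its defect, and
put $\tau=\min B$. Apply Lemma \ref{circuit} to $B$ and $S$. With $n=|I|$ and
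$\bbe=(\alpha_l)_{l\in I}$, relation \eqref{short} reads
\[
\sum_{l\in I}z_l\beta_l^\tau=0,\qquad\mbox{where }z_l=a_l\cdot y_l\alpha_l^{-\tau}.
\]

Up to scalars and signs, the non-zero coordinates of $\ba$ are minors of the matrix with
columns $\bx(m)$, $m\in B_0$. Likewise, those of $(y_l\alpha_l^{-\tau})_l$ are minors of
the matrix with columns $\bx(m,\bal^{m-\tau})$, $m\in B$. The entries of both matrices
have the shape $m^\kappa\alpha_i^e$ with $0\leq m\leq2\tau$ and
$0\leq e\leq\varepsilon\tau$. So by \eqref{far}, each of the two vectors has height at
most
\[
\log t!+t^2\log2\tau+t^2\varepsilon\eta\tau\leq3t^2\varepsilon\eta\tau .
\]
By \eqref{cut} we have $h(\bbe)\geq\eta/t$, and by \eqref{far} we have
$\eta\tau\geq1/\varepsilon$. Hence
\[
h(\bz)\leq6t^2\varepsilon\eta\tau\leq\frac{\tau h(\bbe)}{2n},\qquad
\tau h(\bbe)\geq16t^3\geq2n^2 .
\]
Thus Lemma \ref{scales} applies. It shows that $n\geq3$, so $s\geq1$. For given $s$
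there are at most $t^{s+2}$ possibilities for $I$. For each of them, $\tau$ lies in one
of $e^{O(s)}$ intervals $[x,2x]$. Each of these meets $O(t^4)$ intervals of our
division. So at most $t^{O(s)}$ of the sets $B$ have defect $s$.
\end{proof}

\section{Admissible sets in short intervals}

We have to bound the set $Z^*$ of Lemma \ref{intervals}. We first do so in terms of
$\eta M$, and then show that $\eta M$ is bounded if $Z^*$ is large.

\begin{lemma}\label{small}
Let $\eta>0$. An admissible set $Z$ in an interval of length $M$ has at most
$t^{O(t)}(1+\eta M)$ elements.
\end{lemma}

\begin{proof}
By subdividing and translating, it suffices to prove that $|Z|\leq t^{4t}$ when
$Z\subseteq[0,M]$ and $2t\eta M\leq(t!)^{-c_3}$. Let $\rho<t$ be the rank of $Z$. Call
two characters $\chi,\chi'$ of $\T$ equivalent if $\chi(\bal)/\chi'(\bal)$ is a root of
unity. The characters equivalent to $1$ define a subtorus $H$ of $\T$, which has
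positive dimension because $\eta>0$.

Let $f(\bxi)$ be a minor of order $\rho+1$ of the matrix with columns $\bx(m,\bxi^m)$,
$m\in Z$. It is an integer combination of at most $t!$ characters $\chi$, each with
$h(\chi(\bal))\leq t\eta M$, and $f(\bal)=0$. Collect equivalent characters. The part of
$f$ belonging to the class of $\chi$ takes at $\bal$ a value in $\chi(\bal)\Qab$. By
Lemma \ref{indep}, every part vanishes at $\bal$. Equivalent characters agree on $H$,
so every part vanishes on $\bal H$. Hence $\bal H\subseteq Y$, and Lemma \ref{isolated}
gives $|Z|\leq t^{4t}$.
\end{proof}

In the next proof, the device of omitting the longest multiplicative relation and
comparing B\'ezout's inequality with a bound of Lehmer type is taken from \cite{BMZ}.

\begin{lemma}\label{middle}
Assume $\eta>0$ and \eqref{St}. If an interval of length $M\geq3$ contains an admissible
set $Z$ with $|Z|>t^{4t}$, then
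\[
\log M\leq t^{O(t)}\log(3+\eta M).
\]
\end{lemma}

\begin{proof}
We may assume that $|Z|=t^{4t}+1$ and $Z\subseteq[0,M]$. Put $n=(k-1)|Z|$, so that
$t\leq n\leq t^{O(t)}$. We regard the variety $X$ given by \eqref{X} as lying in
$(\OQ^*)^n$.

Let $\Gamma$ be the group generated by $\alpha_2,\ldots,\alpha_k$. Let $r$ be its rank,
so that $1\leq r<t$, and let $w$ be the order of its torsion subgroup. By Lemma
\ref{isolated}, $\bal$ is an isolated point of a variety defined over $\Q$ by
polynomials of degree at most $tM$. So $\varphi(w)\leq[\Q(\bal):\Q]\leq(tM)^t$, whence
\begin{equation}\label{w}
w\leq2(tM)^{2t}.
\end{equation}

Identify $\Gamma$ modulo torsion with $\Z^r$, and let $\be_i$ be the image of
$\alpha_i$. Let $\Delta\geq1$ be the largest absolute value of a determinant formed from
$r$ of the $\be_i$, and put $E=\Delta M^r$. The height extends to a norm on
$\mathbb R^r$. The ball of radius $\eta$ contains the points $\pm\be_i$, so its volume
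is at least $2^r\Delta/r!$. By Minkowski's second theorem there are multiplicatively
independent $\gamma_1,\ldots,\gamma_r\in\Gamma$ with
\begin{equation}\label{prod}
h(\gamma_1)\cdots h(\gamma_r)\leq r!\,\eta^r/\Delta=r!\,(\eta M)^r/E .
\end{equation}

Let $\Lambda$ be the lattice of all $\lambda\in\Z^n$ such that the monomial with
exponent $\lambda$ takes at $\bp$ a value $\bp^\lambda$ that is a root of unity. This is
the integer kernel of the $r\times n$ matrix with columns $m\be_i$. The matrix has rank
$r$, and its minors of order $r$ are at most $E$ in absolute value. So $\Lambda$ has
rank $n-r$ and determinant at most $2^nE$. By Minkowski's theorem again, $\Lambda$
contains independent vectors $\lambda_1,\ldots,\lambda_{n-r}$ whose $\ell^1$-norms have
product at most $(2n)^nE$. Let $\lambda_{n-r}$ be the longest. The norms of the others
then have product at most $(2n)^nE^{1-1/n}$.

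Let $X'$ be the subvariety of $X$ on which the monomial with exponent $\lambda_j$ equals
$\bp^{\lambda_j}$ for every $j<n-r$. It contains $\bp$ and is defined over
$\Q(\zeta_w)$. By B\'ezout's inequality, the number $D$ of its irreducible components
satisfies
\begin{equation}\label{D}
D\leq(2nt)^nE^{1-1/n}.
\end{equation}
Let $W$ be a component through $\bp$. On $W$, the monomials with exponent in $\Lambda$
generate a group of rank at most $1$ modulo constants. If $b_m$ ($m\in Z$) are integers
with $\sum b_mm=0$, then each of the last $k-1$ coordinates of $\prod_m\bxi_m^{b_m}$ is
such a monomial. So these products generate a group of rank at most $k-1$ modulo
constants, and the group $G$ of Lemma \ref{rigid} has rank at most $k\leq t$. By that
lemma, some $\bxi_m/\bxi_{m'}$ with $m>m'$ is constant on $W$. Its value is $\bal^q$,
where $q=m-m'\leq M$.

Distinct conjugates of $\bal^q$ over $\Q(\zeta_w)$ belong to distinct conjugates of
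$W$, and these are components of $X'$. Hence $[\Q(\zeta_w,\bal^q):\Q(\zeta_w)]\leq D$.
By \eqref{St} it follows that
\[
[\Q(\zeta_{qw},\bal):\Q(\zeta_{qw})]\leq D .
\]
We apply Lemma \ref{lehmer} with $qw$ in place of $w$. Together with \eqref{prod} and
\eqref{D}, it gives
\[
E^{1/n}\leq(2nt)^n\,r!\,(\eta M)^r\,(2\log3Dqw)^{(2r)^{c_4}} .
\]
From \eqref{w}, \eqref{D} and $q\leq M\leq E$ we get $\log3Dqw\leq n^{O(1)}\log E$. So
\[
\log E\leq n^{O(1)}\big(\log(3+\eta M)+\log\log E\big).
\]
For $x,A\geq1$ we have $A\log x\leq x/2+A\log2A$, so the last term can be absorbed. This
leaves $\log M\leq\log E\leq n^{O(1)}\log(3+\eta M)$.
\end{proof}

\section{Proof of the Theorem}

\begin{proof}[Proof of Proposition \ref{main}]
We claim that there is a constant $c_5$ such that every admissible set $Z$ is the union
of a set with at most $t^{c_5t}$ elements and of sets of positive defect, at most
$t^{c_5s}$ of which have defect $s$.

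We may assume that $|Z|\geq2$. After a substitution $Z=m_0+gZ'$, we may also assume that
$Z$ is not contained in one residue class modulo any prime. If \eqref{R} can be
satisfied, the claim follows from Lemma \ref{classes}. Otherwise Lemma \ref{stable}
applies. If $\eta=0$, it gives $|Z|\leq t!$, by \eqref{A1}. If $\eta>0$, we use Lemma
\ref{intervals}, and must show that $|Z^*|\leq t^{O(t)}$. Suppose that $|Z^*|>t^{4t}$.
As \eqref{St} holds, Lemma \ref{middle} and \eqref{range} give
\[
\eta M\leq t^{O(t)}\log(3+\eta M).
\]
So $\eta M\leq t^{O(t)}$, and Lemma \ref{small} gives $|Z^*|\leq t^{O(t)}$. The claim
follows.

By induction on $\rho$, an admissible set of rank $\rho$ has at most
$t^{c_5t}(2t^{c_5})^\rho$ elements. Indeed, a set of rank $0$ is empty, and
\[
t^{c_5t}+\sum_{s=1}^\rho t^{c_5s}\cdot t^{c_5t}(2t^{c_5})^{\rho-s}
=t^{c_5t}\big(1+t^{c_5\rho}(2^\rho-1)\big)\leq t^{c_5t}(2t^{c_5})^\rho .
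\]
Since $\rho\leq t$, the proposition is proved.
\end{proof}

\begin{proof}[Proof of the Theorem]
Let $u$ be given by \eqref{1.1}. For each solution $m$ of \eqref{1.2}, choose a
partition of $\{1,\ldots,k\}$ into blocks $J$ such that
\begin{equation}\label{block}
\sum_{i\in J}P_i(m)\alpha_i^m=0
\end{equation}
and each of these sums is non-degenerate. Blocks with one element are allowed. There are
at most $t^t$ partitions. Fix one, and let $\mathcal Z$ be the set of solutions that
belong to it.

For a block $J$ put $t_J=\sum_{i\in J}t_i$. We assert that the projective point
$(\alpha_i^m)_{i\in J}$ takes at most $t^{O(t_J)}$ values as $m$ runs through
$\mathcal Z$. This is clear if $|J|=1$. Let $|J|\geq2$, and let $Z\subseteq\mathcal Z$
be a finite set on which the values are distinct. Divide $(\alpha_i)_{i\in J}$ by its
first coordinate to get a tuple $\bal$, and use the notation of Section 4 for the
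multiplicities $t_i$, $i\in J$. The vector of coefficients of the $P_i$ is orthogonal to
every $\bx(m)$ with $m\in Z$, and to no $\bx(m)_S$. So \eqref{A1} and \eqref{A2} hold
over $K$. For fixed $Z$, these conditions on $\bal$ define a constructible set over
$\Q$. It has a point over $K$, hence also one over $\OQ$. For that point $Z$ is
admissible, and the assertion follows from Proposition \ref{main}.

As $\sum_Jt_J=t$, the set $\mathcal Z$ splits into $t^{O(t)}$ subsets on each of which
all these projective points are constant. Let $C$ be such a subset. If $|C|<t$, we count
its elements as single progressions. Otherwise take $m_0\in C$, and let $q$ be the
greatest common divisor of the differences of elements of $C$. Then
$\alpha_i^q=\alpha_j^q$ whenever $i,j$ lie in the same block. So for $m\in m_0+q\Z$,
equation \eqref{block} is equivalent to
\[
\sum_{i\in J}P_i(m)\alpha_i^{m_0}=0 .
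\]
The left side is a polynomial in $m$ of degree less than $t$ that vanishes on $C$, so it
is zero. Hence the progression $m_0+q\Z$, which contains $C$, consists of solutions of
\eqref{1.2}.

We have thus written the set of solutions as a union of at most
$t^t\cdot t^{O(t)}\cdot t=t^{O(t)}$ progressions.
\end{proof}

\section{Sequences whose zeros require many progressions}

We prove the lower bound in \eqref{1.3}. The construction is elementary, and we make no
claim to its novelty.

Let $b\geq1$ and $n\geq2$. Let $\mathcal F$ be the set of maps
$f:\{1,\ldots,bn\}\to\{1,\ldots,n\}$ all of whose fibres have $b$ elements. Choose
distinct primes $p_f>n$ for $f\in\mathcal F$, and let $N$ be their product. Put
\[
\alpha_i=\prod_{f\in\mathcal F}\zeta_{p_f}^{\,f(i)},\qquad
\beta_j=\prod_{f\in\mathcal F}\zeta_{p_f}^{\,j},\qquad
u_m=\sum_{i=1}^{bn}\alpha_i^m-b\sum_{j=1}^n\beta_j^m .
\]
The sequence $u$ has period $N$ and satisfies a recurrence of order $(b+1)n$.

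\begin{lemma}
The integers $N/p_f$ $(f\in\mathcal F)$ are zeros of $u$, and no progression consisting
of zeros of $u$ contains two of them.
\end{lemma}

\begin{proof}
For $m=N/p_f$ we have $\alpha_i^m=\beta_{f(i)}^m$ for all $i$, so $u_m=0$. Suppose that
a progression of zeros contains $N/p_f$ and $N/p_g$, where $f\neq g$. Put
$N'=N/(p_fp_g)$. Since $p_f-p_g$ is prime to $p_fp_g$, the progression represents every
multiple of $N'$ modulo $N$. So $u_{N'm}=0$ for all $m$. By the linear independence of
distinct geometric sequences, each $\alpha_i^{N'}$ equals some $\beta_j^{N'}$. This
means that $f(i)\equiv j\bmod p_f$ and $g(i)\equiv j\bmod p_g$. Hence $f(i)=g(i)$ for
all $i$, a contradiction.
\end{proof}

In particular $u$ is not the zero sequence, and
\[
\nu(u)\geq|\mathcal F|=\frac{(bn)!}{(b!)^n}\geq\Big(\frac ne\Big)^{bn}.
\]
For large $t$ take $b=\lfloor\log t\rfloor$ and $n=\lfloor t/(b+1)\rfloor$. Then $u$ has
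order at most $t$, and $bn=t-O(t/\log t)$. We conclude that
\[
\log\nu(t)\geq t\log t-t\log\log t-O(t).
\]
So the constant $c$ in the Theorem cannot be smaller than $1$.

\end{document}
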